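\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Id}{\mathrm{Id}}\newcommand{\om}{\omega}\newcommand{\de}{\delta}
\newcommand{\vt}{\vartheta}\newcommand{\vp}{\varphi}\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}
\newtheorem{Main}{Theorem}\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{defin}[lemma]{Definition}
\numberwithin{equation}{section}

\title[Orbits attracted by elliptic fixed points]{Orbits attracted by elliptic fixed points: analytic examples and the sharp dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct entire symplectic diffeomorphisms of $\R^4$ with a non-resonant elliptic fixed point that attracts an orbit. In Gevrey classes the frequency vector can be prescribed. We also prove that a smooth area-preserving map of the plane never has such a fixed point.
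\end{abstract}
\maketitle

\section{Introduction}

Let $T$ be a symplectic diffeomorphism of $\R^{2n}$ fixing the origin. The origin is \emph{elliptic}, with frequency vector $\om\in\R^n$, when $DT(0)$ is conjugate to the product $S_\om$ of the plane rotations of angles $2\pi\om_1,\dots,2\pi\om_n$. It is \emph{non-resonant} when $k\cdot\om\notin\Z$ for all $k\in\Z^n\smallsetminus\{0\}$. It \emph{attracts an orbit} when $T^t(z)\to0$ as $t\to+\infty$ for some $z\ne0$.

Lyapunov unstable non-resonant fixed points were found in the smooth category by Anosov and Katok \cite{AK}, Douady and Le Calvez \cite{DLC}, and Douady \cite{D}. Analytic examples are more recent. Fayad \cite{F} obtained them for Hamiltonian flows with three or more degrees of freedom, and Berger \cite{B} for surface maps. Fayad, Paradela, Saprykina and Seara \cite{FPSS} proved that, with five or more degrees of freedom, integrable indefinite equilibria can be analytically approximated by unstable ones. These results concern orbits that start near the fixed point and leave it; they do not provide an orbit converging to it.

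An attracted orbit was constructed by Fayad, Marco and Sauzin \cite{FMS}, for a Gevrey map with $n\ge3$ and a frequency vector produced by the construction. They left open the analytic case (see also \cite{FK2}) and the case $n=2$, and they suggested that there might be no regular example for $n=1$. We answer these three questions.

\begin{Main}\label{A}
Let $n\ge2$, $\om^*\in\R^n$ and $R,\gamma>0$. There exist a non-resonant $\om$ with $|\om-\om^*|<\gamma$ and a symplectic diffeomorphism $T$ of $\R^{2n}$ such that
\begin{itemize}
\item $T$ extends to a holomorphic automorphism of $\C^{2n}$, with $|T-S_\om|<\gamma$ on the complex ball of radius $R$;
\item $T(0)=0$, $DT(0)=S_\om$, and the origin attracts an orbit.
\end{itemize}
\end{Main}

In the setting of \cite{FMS} we can prescribe the frequency, which may for instance be Diophantine. The Gevrey norm is $\|f\|_{\alpha,L}=\sum_\ell L^{|\ell|\alpha}\,\ell!^{-\alpha}\sup|\partial^\ell f|$.

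\begin{Main}\label{B}
Let $n\ge2$, $\alpha>1$ and $L,\gamma>0$. For every $\om\in\R^n$ there is a symplectic diffeomorphism $\Psi$ of $\R^{2n}$, $C^\infty$-tangent to $\Id$ at the origin, such that $\|\Psi-\Id\|_{\alpha,L}\le\gamma$ and the origin attracts an orbit of $\Psi\circ S_\om$.
\end{Main}

The restriction $n\ge2$ is necessary.

\begin{Main}\label{C}
A non-resonant elliptic fixed point of a $C^\infty$ area-preserving local diffeomorphism of $\R^2$ attracts no orbit.
\end{Main}

Thus, in each of the analytic, Gevrey and smooth categories, \emph{a non-resonant elliptic fixed point in $\R^{2n}$ can attract an orbit if and only if $n\ge2$}. One question remains open: we do not know whether $\om$ can be prescribed, or even be Diophantine, in Theorem~\ref{A}.

Theorem~\ref{C} was known when the Birkhoff normal form is non-trivial (Moser \cite{M}) and when the frequency is Diophantine (Herman, see \cite{FK1}), because the point is then stable. In general it need not be stable. The rigidity theorem of \cite{AFLXZ} applies to certain pseudo-rotations of the disc, whereas Theorem~\ref{C} is local and assumes nothing on periodic points. Its analogue for holomorphic germs is due to P\'erez-Marco \cite{PM}.

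\section{Preliminaries and outline of the strategy}

It suffices to prove Theorems~\ref{A} and~\ref{B} for $n=2$ and to take a product with rotations. For Theorem~\ref{A} we construct $F=T^{-1}$, together with an orbit that comes out of the origin. The plan is as follows.
\begin{itemize}
\item The orbit stays very close to an invariant plane on which $F$ is a rotation. The distance to this plane serves as a small parameter, as an extra action does in \cite{F}.
\item One resonant term pushes the orbit away from the plane near a given circle. Another carries it along the plane from one circle to the next. As in \cite{FMS}, the frequency is a limit of rational vectors.
\item Analytic terms cannot be localized. Instead, each term vanishes to a suitable order on the circle where the next step of the construction takes place. It is removed by a conjugacy once the frequency has moved.
\end{itemize}

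Write $\R^4=\C^2\ni(z,w)$ and
\[
I=|z|^2,\qquad \theta=\arg z,\qquad J=\tfrac12|w|^2,\qquad \vt=2\arg w .
\]
The form $dI\wedge d\theta+dJ\wedge d\vt$ is twice the canonical one. The Hamiltonian vector field $X_K$ is given by $\dot I=K_\theta$, $\dot J=K_\vt$, $\dot\theta=-K_I$, $\dot\vt=-K_J$. The rotation $S_\om$ adds $2\pi\om_1$ to $\theta$ and $4\pi\om_2$ to $\vt$. The size of an angle is its distance to $2\pi\Z$.

Let $K$ be a real polynomial with $K=O(|w|^{20})$. A real polynomial symplectic automorphism $\Psi$ \emph{has symbol $K$} if $\Psi=\Id+X_K+O(|w|^{37})$. Such a map is the identity on $\{w=0\}$. All our symbols are smooth functions of $(I,J,\theta,\vt)$ for $I>0$. For $I$ in a compact subset of $(0,\infty)$ and $J$ small, the increments under $\Psi$ are therefore
\begin{equation}\label{incr}
\Delta(I,J,\theta,\vt)=(K_\theta,K_\vt,-K_I,-K_J)+O(J^{18}).
\end{equation}

\begin{lemma}\label{symbol}
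Symbols add under composition and change sign under inversion. If $\Psi$ has symbol $K$, then $S_\om\Psi S_\om^{-1}$ has symbol $K\circ S_\om^{-1}$. On any finite-dimensional space of symbols there is a continuous family $K\mapsto\Phi_K$ of automorphisms of bounded degree such that $\Phi_0=\Id$ and $\Phi_K$ has symbol $K$.
\end{lemma}

\begin{proof}
The first assertions follow from $X_K=O(|w|^{19})$ and $DX_K=O(|w|^{18})$. For the last one we use the classical decomposition into shears (see \cite{Fo}). The space lies in the span of finitely many functions $\lambda(z)^i\lambda'(w)^j$ with $j\ge20$, where $\lambda,\lambda'$ are real linear forms. The flow of each such function is $\Id+tX$. Compose these flows.
\end{proof}

For $b>0$ and integers $l\ge2$, $q\ge1$, we use the polynomials
\begin{align*}
\cC_{b,l}&=J^{12}\,(I-2b)^2\,(I-\tfrac b2)^4\,I^{l/2}\sin(l\theta+\vt),\\
\cA_{b,l,q}&=J^{10}\,(I-lJ-b)^2\,(I-\tfrac b2)^4\,I^{q/2}\sin (q\theta)
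\end{align*}
and the \emph{horns}
\[
\cH(b,l,\sigma)=\{J>0,\ |I-lJ-b|\le\sigma J,\ |\theta|\le\sigma,\ |l\theta+\vt|\le\sigma\}.
\]
When $b$ and $l$ are given we put $x=I-lJ-b$ and $\vp=l\theta+\vt$. The variables $(x,\theta)$ and $(J,\vp)$ are again conjugate pairs.

\section{The attraction mechanism}

The first lemma describes how orbits leave the circle $\{I=b,\ w=0\}$. It needs only one resonance, so it survives a change of frequency along that resonance.

\begin{lemma}\label{horn}
Given $b,l$, $c>0$ and $M\ge1$, there is $M_1\ge1$ with the following property. Let $l\om_1+2\om_2\in\Z$ and $F=\Psi\circ S_\om$, where $\Psi$ has symbol
\[
c\,\cC_{b,l}+J^{10}x^2r_1+J^{10}(I-b)^4r_2+J^{12}(I-b)^2r_3 .
\]
Assume that, for $|I-b|\le b/4$ and $J\le1/M$, the $r_i(I,J,\theta,\vt)$ have $C^1$ norm at most $M$ and the error in \eqref{incr} is at most $MJ^{18}$. Let $\sigma\le1/M_1$, and let an orbit start with $J>0$, $|x|\le\sigma J$ and $|\vp|\le\sigma$. As long as $J\le\sigma/M_1$, these inequalities persist, $J$ increases at each step by at least $J^{12}/M_1$, and $|\theta_t-\theta_0-2\pi t\om_1|\le M_1\sigma$.
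\end{lemma}

\begin{proof}
The rotation $S_\om$ preserves $x$, $J$ and $\vp$. Put $y=x/J$ and $h=uJ^{11}$, where $u=cb^2(b/2)^4b^{l/2}$. For $|y|\le1$ we have $I-b=O(J)$, and \eqref{incr} gives the increments under $F$:
\begin{align*}
\Delta J&=hJ\big(\cos\vp+O(y^2+J)\big),&\Delta x&=hJ\,O(y^2+J),\\
\Delta\vp&=h\big(-12\sin\vp+O(y^2+J)\big),&\Delta\theta&=2\pi\om_1+h\,O(|y|+J).
\end{align*}
For small $y,\vp,J$ we get $\Delta J\ge hJ/2$ and, with $M'$ depending only on $b,l,c,M$,
\begin{align*}
|y_{t+1}|&\le(1-h_t/2)|y_t|+M'h_tJ_t,\\
|\vp_{t+1}|&\le(1-h_t)|\vp_t|+M'h_t(y_t^2+J_t).
\end{align*}
So $|y|,|\vp|\le\sigma$ persists if $M_1$ is large. Moreover $\sum h_tJ_t\le2\sum\Delta J=O(\sigma)$. Summing the inequality for $y$ then gives $\sum h_t|y_t|=O(\sigma)$, and the bound on $\theta$ follows.
\end{proof}

The second lemma uses two resonances to pass from the circle $I=b/2$ to the circle $I=b$.

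\begin{lemma}\label{transfer}
Let $q\om_1\in\Z$, $l\om_1+2\om_2\in\Z$ and $l'=l+q$. Let $c,\eps>0$ and let $\Psi$ have symbol $c\,\cC_{b,l}$. Set
\[
F_a=\Phi_{\eps\cA_{b,l,q}+a^2\cC_{b/2,l'}}\circ\Psi\circ S_\om .
\]
For every $\sigma\in(0,1)$ there are $\sigma',\kappa,M>0$ such that the following holds for all small $a>0$. The orbit of any point of $\cH(b/2,l',\sigma')$ with $J\le\kappa a$ reaches, at some time $\tau$, a point where
\[
|x|\le\sigma J,\qquad|\vp|\le\sigma,\qquad|\theta-2\pi\tau\om_1|\le\sigma .
\]
Up to that time $I\le2b$ and $J\le Ma$, and $J$ increases at each step by at least $a^2J^{12}/M$.
\end{lemma}

\begin{proof}
Constants are independent of $a$ and $\sigma'$. The total symbol is
\[
K=A\sin\psi+C\sin\vp+B\sin\chi,\qquad\psi=q\theta,\quad\chi=\vp+\psi,
\]
where $A,C,B\ge0$ depend on $(I,J)$ and come from $\cA_{b,l,q}$, $\cC_{b,l}$, $\cC_{b/2,l'}$ respectively. Put $\xi=I-b/2$. For $\xi>0$, $x<0$ and small $J$,
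\begin{equation}\label{sizes}
A\asymp J^{10}\xi^4x^2,\qquad C\asymp J^{12}\xi^4,\qquad B+C\asymp J^{12}(a^2+\xi^4).
\end{equation}
Since $K$ is $S_\om$-invariant, we may replace the angles along the orbit by $\theta_t-2\pi t\om_1$ and $\vt_t-4\pi t\om_2$. We then interpolate linearly between integer times. By \eqref{incr}, the resulting path satisfies, up to errors $O(J^{18})$,
\begin{align*}
\dot I&=qA\cos\psi+lC\cos\vp+l'B\cos\chi,\\
\dot J&=C\cos\vp+B\cos\chi,\\
-\dot\theta&=A_I\sin\psi+C_I\sin\vp+B_I\sin\chi,\\
-\dot\vt&=A_J\sin\psi+C_J\sin\vp+B_J\sin\chi .
\end{align*}
We work as long as $|\psi|,|\vp|,|\chi|\le1$ and $J\le\sqrt a$. The estimates below show that these bounds are never reached.

\medskip\noindent\textbf{1. Up to the level $J=\kappa a$.}
While $|\xi-l'J|\le J$ we have $B\asymp a^2J^{12}$ and $A,C=O(J^{14})$. For small $\kappa$ it follows that $\dot J\asymp B$ and $d(\xi-l'J)/dJ=O(\kappa^2)$. We fix $\kappa$ so that $|\xi-l'J|\le J/2$ persists. In particular $\xi\ge J$.

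Put $N=|\theta|+|\chi|$. Both $\dot\theta$ and $\dot\chi+12(B/J)\sin\chi$ are $O\big((J^{13}+a^2J^{12})N+J^{18}\big)$. The term $12(B/J)\sin\chi$ decreases $|\chi|$, so
\[
dN/dJ\lesssim(1+J/a^2)N+J^6/a^2 .
\]
By Gronwall's lemma, $N\lesssim\eta:=\sigma'+a^4$ up to the time $t_0$ at which $J=\kappa a$.

\medskip\noindent\textbf{2. The actions after $t_0$.}
We follow the path until $x=-\sigma J/2$. While $\xi\ge J$, \eqref{sizes} gives $A\gtrsim J^{14}$ and $B+C\gtrsim J^{16}$. These dominate the errors, so
\[
\dot J\asymp B+C,\qquad\dot x\gtrsim A,\qquad\dot\xi-\dot J\gtrsim A .
\]
Hence $\xi\ge J$ persists. Distinguishing the cases $\xi\le b/4$ and $\xi\ge b/4$, we obtain
\[
\frac{\dot J}{J^2}\lesssim A\,\frac{a^2+\xi^4}{\xi^4x^2}\lesssim\Big(\frac{a^2}{\xi^4}+1\Big)\dot\xi+\frac{\dot x}{x^2}.
\]
Suppose that $J$ reaches the value $La$. Integrate from that time, using $\xi\ge La$ and $|x|\ge\sigma J/2$:
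\[
\frac1{La}-\frac1J\lesssim\frac1{L^3a}+1+\frac1J .
\]
Taking for $L$ a large constant gives $J\lesssim a$. Thus $J\asymp a$ throughout this step. The step ends in finite time because $\dot J\gtrsim a^{14}$.

\medskip\noindent\textbf{3. The angles after $t_0$.}
Let $D=a^{12}(a^2+\xi^4)$, which increases with time. Since $\xi,|x|\gtrsim a$, we have $\dot J\asymp D\lesssim A\lesssim\dot\xi$. In particular $\int D\,dt\lesssim a$. Moreover
\begin{gather*}
|A_I|+|A_J|\lesssim A/a,\qquad|C_J|+|B_J|\lesssim D/a,\\
|C_I|\lesssim a^{12}\xi^3\lesssim D/a,\qquad|B_I|\lesssim a^{14}\le D .
\end{gather*}
Put $P=A\sin\psi$. In its derivative the terms $qAA_I\sin\psi\cos\psi$ cancel:
\begin{align*}
\dot P={}&\sin\psi\,\big[A_I(\dot I-qA\cos\psi)+A_J\dot J\big]\\
&-qA\cos\psi\,\big[C_I\sin\vp+B_I\sin\chi+O(a^{18})\big].
\end{align*}
Both $\dot I-qA\cos\psi$ and $\dot J$ are $O(D)$, and $|\chi|\le|\vp|+|\psi|$. Hence
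\[
|\dot P|\lesssim(D/a)|P|+(\dot D+a^{14}\dot\xi)|\vp|+a^{18}\dot\xi .
\]
At time $t_0$ we have $A\asymp D$, so $|P|\lesssim D\eta$. Let $\vp^*(t)=\sup_{[t_0,t]}|\vp|$. Gronwall's lemma gives $|P|\lesssim D(\eta+\vp^*)$, and therefore $|\psi|\lesssim\eta+\vp^*$. Finally,
\[
|\dot\vp|\lesssim|P|/a+(D/a)(|\vp|+|\psi|)+a^{18}\lesssim(D/a)(\eta+\vp^*).
\]
A last use of Gronwall's lemma gives $\vp^*\lesssim\eta$. So all the angles remain $O(\eta)$.

We choose $\sigma'$ small, and take for $\tau$ the first integer time after the end of step~2. One iterate changes the coordinates by $O(a^9)$ only, so the required inequalities hold at time $\tau$.
\end{proof}

\section{Proof of Theorem \ref{A}}

\begin{defin}
A \emph{stage} with data $(b,l,q,\om)$ is a map $F=G\Psi S_\om G^{-1}$ such that:
\begin{itemize}
\item $\om_1$ is rational with denominator $q$, and $l\om_1+2\om_2\in\Z$;
\item $G$ has a symbol, and $\Psi$ has symbol $c\,\cC_{b,l}+R_1+R_2$ with $c>0$, where $R_1,R_2$ are polynomials of the form
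\begin{align*}
R_1&=J^{10}(I-b)^4f_1(I,J)\sin (q\theta),\\
R_2&=J^{10}(I-b)^4f_2(I,J)\sin((l-q)\theta+\vt),
\end{align*}
with $f_1,f_2$ smooth for $I>0$.
\end{itemize}
\end{defin}

A \emph{box} $Q$ is the part of a horn where $J^-\le J\le J^+$, with $J^->0$. A path in $Q$ \emph{crosses} $Q$ if it joins these two levels. We say that $(\bar G,\bar Q)$ \emph{covers} $(G,Q)$ under $F$, in time $t\ge1$ and within radius $\rho$, if every path crossing $\bar Q$ has a subpath $\gamma$ such that $G^{-1}F^t\bar G\gamma$ crosses $Q$ and $|F^j\bar G\gamma|<\rho$ for $0\le j\le t$. The covering is \emph{robust} if it also holds for all maps uniformly close enough to $F$ on the ball of radius $\rho$.

\begin{prop}\label{step}
Let $F$ be a stage and $\sigma\in(0,1)$. Let $Q$ be any box in $\cH(b,l,\sigma)$ whose upper level $J^+$ is small enough, in terms of the stage and $\sigma$. There exist a stage $\bar F$ and $\bar\sigma\in(0,1)$ such that:
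\begin{itemize}
\item[(a)] $\bar b=b/2$ and $\bar l=l+\bar q$, with $\bar q$ as large as we wish;
\item[(b)] $\bar\om$ is as close to $\om$ as we wish, and $\bar F^{\pm1}$ is as close as we wish to $F^{\pm1}$ on any given complex ball;
\item[(c)] for every small enough $\bar J^+$ there is a box $\bar Q$ in $\cH(\bar b,\bar l,\bar\sigma)$, with upper level $\bar J^+$, such that $(\bar G,\bar Q)$ robustly covers $(G,Q)$ under $\bar F$ within radius $2\sqrt b$.
\end{itemize}
\end{prop}

\begin{proof}
Choose $M$ so that $\Psi$ satisfies the bounds of Lemma~\ref{horn} with room to spare. Let $M_1$ be given by that lemma, put $\sigma_1=\sigma/(4M_1)$, and require $2J^+\le\sigma_1/M_1$.

\medskip\noindent\textbf{1. The new stage.}
Take $\bar\om$ close to $\om$ with $l\bar\om_1+2\bar\om_2=l\om_1+2\om_2$, and with $\bar\om_1$ rational of large denominator $\bar q>q$. The terms $R_1,R_2$ are imaginary parts of polynomial eigenfunctions of $S_{\bar\om}$, with eigenvalues $e^{\pm2\pi iq\bar\om_1}\ne1$. So there is a polynomial symbol $Z$ with $Z-Z\circ S_{\bar\om}^{-1}=R_1+R_2$. Let $H=\Phi_Z$. By Lemma~\ref{symbol},
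\[
H^{-1}\Psi S_{\bar\om}H=\tilde\Psi S_{\bar\om},\quad\text{where $\tilde\Psi$ has symbol }c\,\cC_{b,l}.
\]
Take $\eps$ small and then $a$ small, and set
\[
\Phi=\Phi_{\eps\cA_{b,l,\bar q}+a^2\cC_{b/2,\bar l}},\qquad\bar G=GH,\qquad\bar F=\bar G\,\Phi\tilde\Psi S_{\bar\om}\,\bar G^{-1}.
\]
This is a stage, with $\bar c=a^2$, $\bar R_1=\eps\cA_{b,l,\bar q}$ and $\bar R_2=c\,\cC_{b,l}$. In the old coordinates it reads
\[
G^{-1}\bar FG=(H\Phi H^{-1})\Psi\,S_{\bar\om}.
\]
The polynomial map $H\Phi H^{-1}$ has bounded degree and tends to $\Id$ as $\eps,a\to0$. This gives (a) and (b). It also shows that $G^{-1}\bar FG$ satisfies the hypotheses of Lemma~\ref{horn} with the constant $M$, the two new terms being those in $r_1$ and $r_3$.

\medskip\noindent\textbf{2. The orbits.}
Apply Lemma~\ref{transfer} to $\bar G^{-1}\bar F\bar G$ with precision $\sigma_1/2$, and let $\bar\sigma$ be the resulting $\sigma'$. Let $\bar J^+\le\kappa a$. For $p\in\cH(\bar b,\bar l,\bar\sigma)$ with $J\le\bar J^+$, put $p_j=G^{-1}\bar F^j\bar Gp$. The map $H$ moves the coordinates by $O(J^9)$. So, for small $a$, the orbit $(p_j)$ stays in $\{J<J^-/2\}$ until it reaches a point where $|x|\le\sigma_1J$, $|\vp|\le\sigma_1$ and $|\theta-2\pi j\bar\om_1|\le\sigma_1$. From then on Lemma~\ref{horn} applies. As long as $J\le2J^+$, the action $J$ increases and
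\begin{equation}\label{arrive}
|x|\le\sigma J/2,\qquad|\vp|\le\sigma/2,\qquad|\theta-2\pi j\bar\om_1|\le\sigma/2 .
\end{equation}
The maps $G$ and $\bar G$ are the identity on $\{w=0\}$. Hence $|\bar F^j\bar Gp|\le\sqrt{3b}$ throughout, if $J^+$ and $a$ are small.

\medskip\noindent\textbf{3. The covering.}
By the lower bounds on the increments of $J$, there is a time $t$ before which all orbits starting at level $\bar J^+$ have reached $J\ge2J^+$. Take $t$ to be a multiple of $\bar q$. Since $\{w=0\}$ is invariant, we can choose $\bar J^-$ so small that the orbits starting at level $\bar J^-$ stay in $\{J<J^-/2\}$ up to time $t$.

The function $p\mapsto\max_{j\le t}J(p_j)$ is continuous. So a path crossing $\bar Q$ has a subpath along which this function goes from $J^-/2$ to $2J^+$, staying between these values. There the maximum is attained at $j=t$. By \eqref{arrive}, the points $p_t$ form a path in $\cH(b,l,\sigma/2)$ joining the levels $J^-/2$ and $2J^+$. This gives the covering, and the margins make it robust.
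\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The vectors $\om$ with $\om_1$ rational and $l\om_1+2\om_2\in\Z$ for some $l\ge2$ are dense. Choose one close to $-\om^*$. Start from the stage $\Phi_{c\,\cC_{1,l}}S_\om$, with $G=\Id$ and $c$ small. Proposition~\ref{step} yields inductively stages $F_j$, with $b_j=2^{-j}$, and boxes $Q_j$.

We choose the denominators so that $l_j>2j$ and $q_{j+1}>j(l_j+2)$. Then the frequency $\om^{(j+1)}$ has no resonance $k$ with $0<|k|_\infty\le j$. Indeed, such a resonance would give $2k_1\equiv k_2l_j\pmod{q_{j+1}}$, hence $2k_1=k_2l_j$, hence $k=0$.

We make each perturbation so small that the non-resonance conditions and the coverings already obtained hold in the limit, and that the $F_j^{\pm1}$ converge locally uniformly on $\C^4$. The limit $F$ is a real symplectic automorphism of $\C^4$. Its linear part at the fixed point $0$ is a non-resonant rotation, to which $F^{\pm1}$ is as close as required. For every $j$, $(G_{j+1},Q_{j+1})$ covers $(G_j,Q_j)$ under $F$, in some time $t_j$ and within radius $2\sqrt{b_j}$.

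Let $T=F^{-1}$ and $s_j=t_0+\dots+t_{j-1}$. Chaining $N$ coverings gives a point $p\in Q_0$ with $|T^t(p)|\le2\sqrt{b_j}$ for $s_j\le t\le s_{j+1}$ and all $j<N$. The box $Q_0$ is compact and does not contain $0$. So some $p\ne0$ has this property for all $j$, and then $T^t(p)\to0$.
\end{proof}

\section{Proof of Theorem \ref{B}}

Here localized perturbations are available, and we follow a chain of resonances in the spirit of \cite{DLC,D}. Fix $L_1>L$. By \cite[Appendix A]{FMS}, the time-one maps $\phi_h,\phi_K$ of Hamiltonians $h,K$ with small enough $(\alpha,L_1)$-norms satisfy
\[
\|\phi_K\circ\phi_h-\Id\|_{\alpha,L}\lesssim\|h\|_{\alpha,L_1}+\|K\|_{\alpha,L_1}.
\]
We use standard action-angle variables $(I_i,\theta_i)$, with $\dot I=K_\theta$ and $\dot\theta=-K_I$. All auxiliary objects are Gevrey of some exponent in $(1,\alpha)$. The auxiliary functions of $I$ have compact support in $(0,\infty)^2$, so they define functions on $\R^4$ of finite $(\alpha,L_1)$-norm.

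Let $\Gamma\colon[0,\infty)\to(0,\infty)^2$ be a regular embedded staircase with rounded corners, descending to the origin. Its $j$th step is parallel to the basis vector $e_{i(j)}$. Let $U_j$ be a compact parameter interval containing a neighbourhood of this step and of its corners, chosen so that $U_j\cap U_{j+2}=\emptyset$. The support of $\Gamma_i'$ lies in the interiors of the $U_j$ with $i(j)=i$.

\medskip\noindent\textbf{1. Frequencies.}
Take a bump function $\rho_j$ equal to $1$ on $U_j$ and to $0$ on the other intervals of the same parity. There is a function $h_j(I)$ with $\nabla h_j\circ\Gamma=\rho_je_{i(j)}$. Indeed, this prescribes its normal derivative along $\Gamma$, and we give it the values $-\int_u^\infty\rho_j\Gamma'_{i(j)}$; both vanish for large $u$. Choose $\de_j$ with $\om_{i(j)}+\de_j=p_j/q_j$ rational, so small that $h=-2\pi\sum\de_jh_j$ has small norm. Then $\phi_hS_\om$ preserves the actions. Over $\Gamma(U_j)$ it rotates $\theta_{i(j)}$ by $2\pi p_j/q_j$.

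\medskip\noindent\textbf{2. Drift.}
Let $(\chi_k)$ be a locally finite partition of unity on $[0,\infty)$ with compact supports. Choose functions $V_{jk}(I)$ with $V_{jk}\circ\Gamma=\mathbf 1_{U_j}\chi_k\Gamma'_{i(j)}$, whose supports meet $\Gamma$ only over a compact subset $U'_j$ of the interior of $U_j$. Take $V_{jk}=0$ if $\chi_k$ vanishes on $U_j$. Set
\[
K=\sum_{j,k}\eps_k\,V_{jk}(I)\,q_j^{-1}\sin\big(q_j(\theta_{i(j)}-\theta_j^*)\big).
\]
Let $u_t$ solve $\dot u=\sum\eps_k\chi_k(u)$ with $u_0=0$. We choose the $\eps_k>0$ so small that $K$ has small norm whatever the phases $\theta_j^*$, and that every interval $[u_t,u_{t+1}]$ meeting $U_j'$ lies in $U_j$. Note that $u_t\to\infty$.

\medskip\noindent\textbf{3. Phases.}
Define $\theta^0=0$ and $\theta^{t+1}=\theta^t+2\pi\om-\nabla h(\Gamma(u_t))$. The integers $t$ with $u_t\in U_j$ are consecutive. So $q_j\theta^{t+1}_{i(j)}$ takes the same value modulo $2\pi$ for all of them, and we let $q_j\theta^*_j$ be this value.

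On $\Gamma([u_t,u_{t+1}])\times\{\theta^{t+1}\}$, every term of $K$ that is not locally zero has sine $0$ and cosine $1$. There $\dot\theta=0$ and $\dot I=\Gamma'(u)\sum\eps_k\chi_k(u)$. Hence $\phi_K\phi_hS_\om$ maps $(\Gamma(u_t),\theta^t)$ to $(\Gamma(u_{t+1}),\theta^{t+1})$, and this orbit tends to $0$. The functions $h$ and $K$ are $C^\infty$ limits of functions vanishing near the origin, so they are flat there. Thus $\Psi=\phi_K\phi_h$ has the required properties.\qed

\section{Proof of Theorem \ref{C}}

We show that either an invariant curve surrounds the origin, or there are nested discs around it such that an orbit near the boundary of one disc later visits the boundary of the preceding one. These boundaries play the role of P\'erez-Marco's quasi-invariant curves \cite{PM}.

\subsection{The inductive step}
Two absolute integers $m,k$ are fixed below.

\begin{defin}
Let $g$ be a smooth area-preserving diffeomorphism of $\R^2$, $D$ a closed topological disc, and $\ell,\de>0$. The triple $(g,D,\ell)$ is \emph{$\de$-admissible} if:
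\begin{itemize}
\item $g(0)=0$ and $Dg(0)$ is the rotation of angle $\pm\de$, with $\de/2\pi$ irrational;
\item $B(0,\ell)\subset D$ and $\operatorname{diam}D\le\ell\,\de^{-1/20}$;
\item on the $\ell$-neighbourhood of $D$, we have $|g-\Id|\le\ell/(4m)$ and $\|D^jg\|\le2\ell^{1-j}$ for $1\le j\le k$.
\end{itemize}
\end{defin}

\begin{prop}\label{dich}
There are $m,k$ and $\de_0>0$ such that, for every $\de$-admissible triple with $\de\le\de_0$, one of the following holds.
\begin{itemize}
\item[(a)] Some iterate of $g$ has an invariant Jordan curve in $D$ surrounding $0$.
\item[(b)] There is a $\de'$-admissible triple $(g^t,D',\ell')$, with $t\ge1$, $\de'\le\de$, $D'\subset D$ and $\ell'\le\ell/2$, such that every point within $\ell'$ of $\partial D'$ has a forward $g$-iterate within $\ell$ of $\partial D$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose that $z_t=f^t(z_0)\to0$ with $z_0\ne0$. After a linear change of variables, $Df(0)$ is a rotation. By cutting off a generating function and passing to a tail of the orbit, we may assume that $f$ is an area-preserving diffeomorphism of $\R^2$. Choose an iterate $g_0$ of $f$ whose rotation angle $\de$ is very small. For small $\rho<|z_0|$, the triple $(g_0,D_0,\ell_0)=(g_0,\bar B(0,\rho),\rho/4)$ is $\de$-admissible.

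Apply Proposition~\ref{dich} repeatedly. Case (a) never occurs, since the curve would separate $z_0$ from $0$. So we obtain an infinite sequence $(g_j,D_j,\ell_j)$. Choose $s$ such that $|z_t|<\rho/2$ for all $t\ge s$.

If $z_s$ belongs to every $D_j$, then $|g_j(z_s)-z_s|\le\ell_j\to0$. So $z_s$ is recurrent, which is absurd. Hence $z_s\notin D_j$ for some $j$. Let $y$ be the first point of its $g_j$-orbit in $D_j$. The map $g_j$ moves the points of $B(y,\ell_j)$ by at most $\ell_j/4$, so $g_j^{-1}(y)$ lies in this ball. Thus $y$ is within $\ell_j$ of $\partial D_j$. Applying (b) $j$ times, we find a later point of the orbit within $\rho/4$ of $\partial D_0$. This contradicts the choice of $s$.
\end{proof}

The rest of this section proves Proposition~\ref{dich}. By rescaling and reflecting, we assume that $\ell=1$ and that the angle is $+\de$. The order of the choices matters. We fix absolute exponents $C_1$ and then $C_0$, put $a=20C_0+1$ and $b=3a$, and then choose $m$, $k$ and $\de_0$ in this order. The letter $C$ denotes absolute exponents independent of $C_0,a,b,m,k$. The constants in $O(\cdot)$ and $\lesssim$ may depend on $m$ and $k$; they are absorbed by taking $\de_0$ small.

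\subsection{An interpolating Hamiltonian}
We use a Hamiltonian form of the discrete averaging of Gelfreich and Vieiro \cite{GV}. Let $\Omega$ be the area form, and define $X_H$ by $\Omega(X_H,\cdot)=-dH$. For an area-preserving map $h$, the $1$-form
\[
\beta_h=\tfrac12\,\Omega\big(h(z)-z,\ d(h(z)+z)\big)
\]
is closed. Let $c_0,\dots,c_m$ satisfy $\sum c_jP(j)=P'(0)$ for all polynomials $P$ of degree at most $m$. Define $K[h]$, up to a constant, by
\[
dK[h]=-\sum_jc_j\beta_{h^j}.
\]
The vector field of $K[h]$ is natural under affine changes of coordinates.

Put $K=K[g]$ with $K(0)=0$. Let $X$ be its vector field, $\phi^t$ its flow and $H$ its Hessian matrix. On the $\frac12$-neighbourhood of $D$, the $C^{k-1}$ norm of $\nabla K$ is $O(1)$. Moreover $\nabla K(0)=0$ and $H(0)=\kappa\,\Id$, where $\kappa=\sum c_j\sin (j\de)=\de+O(\de^{m+1})$.

Call $z\in D$ \emph{slow} if $|g(z)-z|\le\de^{1/3}$ and $|\tr Dg(z)-2|\le\de^{1/7}$.

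\begin{lemma}\label{slow}
At a slow point, $|g-\phi^1|+\|Dg-D\phi^1\|\lesssim\de^{m/15}$.
\end{lemma}

\begin{proof}
Let $\eta=\de^{1/7}$. The traceless part of $Dg(z)$ is bounded and has determinant $O(\eta)$. After a rotation its diagonal is zero. A diagonal rescaling then gives $L\in SL_2(\R)$ with $\|L\|\lesssim\eta^{-1/4}$ and $\|L^{-1}Dg(z)L-\Id\|\lesssim\eta^{1/2}$.

Express $g$ in the coordinate $u$ defined by $z+\eta^{3/2}Lu$. The displacement at $u=0$ is $O(\de^{1/3}\eta^{-7/4})=O(\de^{1/12})$. The derivatives of order $j\ge2$ are $O(\eta^{3(j-1)/2-(j+1)/4})=O(\eta^{3/4})$. So $g$ is $O(\de^{1/14})$-close to $\Id$ in $C^k$ on $|u|\le1$. Apply Lemma~\ref{interp} and return to the original coordinates, which costs a factor $\|L\|^2\lesssim\de^{-1/14}$.
\end{proof}

\subsection{The isochronous disc}
Let $W_E$ be the component of $\{K\le E\}$ containing $0$, and let $\gamma_E=\partial W_E$. When $\gamma_E$ is a periodic orbit, denote its period by $\tau(E)$. Put $\tau_0=2\pi/\kappa$. For $E\le2\de^5$, $W_E$ is a nearly round disc of radius $r\asymp\sqrt{E/\de}$, and
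\begin{equation}\label{centre}
|\nabla K|\asymp\de r\ \text{ on }\gamma_E,\qquad\tau(E)=\tau_0+O(r/\de^2).
\end{equation}
Consider the levels $E$ with the following properties:
\begin{itemize}
\item[(i)] $W_E$ is a disc of slow points, contained in $D$, in which $0$ is the only critical point of $K$;
\item[(ii)] $|\nabla K|\ge\de^{C_1}$ on $W_E\smallsetminus W_{\de^5}$;
\item[(iii)] $|\tau(E')-\tau_0|\le\de^b$ for $0<E'\le E$.
\end{itemize}
All small levels have these properties. By (ii) and \eqref{centre}, the largest interval of such levels is closed on the right. Let $E_*$ be its endpoint and $W=W_{E_*}$. We show that neither slowness nor (ii) can be the reason for stopping at $E_*$.

The first of the two lemmas is akin to the displacement bound of \cite{AFLXZ}.

\begin{lemma}\label{margin}
On $W$, the quantities $|\nabla K|$ and $|g-\Id|$ are $O(\de^{9/20})$, and $\tr Dg-2=O(\de^{1/5})$.
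\end{lemma}

\begin{proof}
The area of $W$ equals $\int_0^{E_*}\tau\asymp E_*/\de$ and is $O(\de^{-1/10})$. So $E_*\lesssim\de^{9/10}$.

A segment issued from $z\in W$ on which $K\le K(z)$ stays in $W$, where $0\le K\le E_*$. Taking it along $-\nabla K(z)$ gives $|\nabla K|^2\lesssim E_*$. Let $\lambda$ be the least eigenvalue of $H(z)$. If $\lambda<0$, taking the segment along a suitably oriented eigenvector gives $|\lambda|^3\lesssim E_*$. If $\lambda\ge\de^{1/5}$, then $K$ is convex on a ball of radius $\asymp\de^{1/5}$ around $z$. It has a minimum inside this ball, at which $H\gtrsim\de^{1/5}$. This minimum lies in $W$, so it is the origin, where $H=\kappa\,\Id$: a contradiction. Therefore $\det H=O(\de^{1/5})$.

Finally, $\phi^1(z)-z$ and $D\phi^1(z)-\exp DX(z)$ are $O(|\nabla K(z)|)$, and $\tr\exp DX-2=O(|\det H|)$. Lemma~\ref{slow} concludes the proof.
\end{proof}

\begin{lemma}\label{saddle}
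There is an absolute $C_1\ge10$ with the following property. If $\de^5\le E\le E_*$ and $h:=\min_{\gamma_E}|\nabla K|\le2\de^{C_1}$, then $\tau'(E)\ge1$.
\end{lemma}

\begin{proof}
Write $\Lambda$ for quantities $\de^{-C}$, with $C$ independent of $C_1$. We first study a point $z\in\gamma_E$ where $|\nabla K|\le\de^{10}$.

We claim that $\det H(z)\le-\de^2$. Otherwise $\|e^{tDX(z)}\|\lesssim1/\de$ for $0\le t\le\tau(E)$, because $DX$ is traceless and $\tau(E)\lesssim1/\de$. Then $u(t)=\phi^t(z)-z$ satisfies $|u|\lesssim\de^{-2}(\de^{10}+\sup|u|^2)$, so $|u|\lesssim\de^8$ over a whole period. This is impossible, since $\gamma_E$ surrounds a disc of radius $\asymp\de^2$.

Newton's method now gives a saddle point $c$ with
\[
v:=z-c=H^{-1}\nabla K+O(\Lambda|\nabla K|^2),
\]
the right-hand side being evaluated at $z$. As $c\notin W_E$, the function $K$ is not increasing on the segment from $c$ to $z$. Its derivative there is $s\big(\langle v,Hv\rangle+O(|v|^3)\big)$, for $s\in[0,1]$. Hence
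\begin{equation}\label{sign}
q(z):=\langle\nabla K,H^{-1}\nabla K\rangle\le\Lambda|\nabla K|^3 .
\end{equation}

By Stokes' formula, $\tau'(E)=\oint_{\gamma_E}\dv Y\,dt$ for any vector field $Y$ with $dK(Y)=1$. We adapt $Y$ to the saddles. Let $\rho\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[-\frac12,\infty)$. Set
\[
M=\big(H^2+\de^2\rho(\de^{-2}\det H)\,\Id\big)^{-1/2},\quad N=\langle\nabla K,M\nabla K\rangle,\quad Y=\frac{M\nabla K}N .
\]
The matrices $M^{\pm1}$ and $DM$ are bounded by $\Lambda$, and
\[
\dv Y=\frac{\tr(MH)}N-\frac{2\langle M\nabla K,HM\nabla K\rangle}{N^2}+O\Big(\frac\Lambda{|\nabla K|}\Big).
\]
Where $|\nabla K|>\de^{10}$, this is $O(\Lambda)$. At the other points of $\gamma_E$ we have $M=|H|^{-1}$, so $\tr(MH)=0$ and
\[
\dv Y=-2q/N^2+O(\Lambda/|\nabla K|).
\]
By \eqref{sign}, $\dv Y\ge-\Lambda/h$ on all of $\gamma_E$.

At a point of $\gamma_E$ where $|\nabla K|=h$, the derivative of $|\nabla K|^2$ along $X$ vanishes. So $\nabla K$ is an eigenvector of $H$, and $|q|\gtrsim h^2$. If $C_1$ is large, \eqref{sign} forces $-q\gtrsim h^2$. During a time $\de^3$ along the flow, $\nabla K$ and $H$ change by $O(\de^3h)$, so $q$ changes by $O(\de h^2)$. Thus $\dv Y\ge1/(\Lambda h^2)$ during that time. Altogether $\tau'(E)\ge1/(\Lambda h^2)-\Lambda/h$, which is at least $1$ if $C_1$ is large.
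\end{proof}

Suppose that equality occurs in (ii) at a point of some $\gamma_E$. Then $E\ge2\de^5$ by \eqref{centre}. Following the gradient line inwards from that point, we see that Lemma~\ref{saddle} applies on an interval of levels of length $\asymp\de^{2C_1}$. This contradicts (iii), as we shall have $b>2C_1$. So (ii) is strict, and slowness is strict by Lemma~\ref{margin}. The maximality of $E_*$ leaves two cases:
\[
|\tau(E_*)-\tau_0|=\de^b,\qquad\text{or}\qquad W\cap\partial D\ne\emptyset .
\]

In both we need bounds on the flow. Let $Y_0=\nabla K/|\nabla K|^2$. Along an orbit on which $|\nabla K|\ge h$, we have $D\phi^tX=X$ and $D\phi^tY_0=Y_0+s(t)X$ with $|\dot s|\lesssim h^{-2}$. Hence
\begin{equation}\label{flow}
\|D\phi^t\|\lesssim h^{-2}(1+|t|).
\end{equation}
On $W_{\de^5}$, the matrix $DX$ is antisymmetric up to $O(\de^2)$. So there $\|D\phi^t\|\lesssim1$ for $|t|\le2\tau_0$.

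\subsection{The case $|\tau(E_*)-\tau_0|=\de^b$}
We use Moser's theorem \cite{M} in the following form. There are $r_0$ and $\eps_0>0$ such that an embedding of $\R/\Z\times[0,1]$ into the cylinder has an invariant essential circle whenever it is $\eps_0$-close in $C^{r_0}$ to $(s,r)\mapsto(s+r,r)$ and every essential circle meets its image.

In this subsection, \emph{polynomial} means bounded by a power of $1/\de$ whose exponent depends on $b$ but not on $m$ or $k$. Let $E_1=\de^{2b+7}$. By \eqref{centre}, $|\tau-\tau_0|\lesssim\de^{b+1}$ on $(0,E_1]$, and $1/|\nabla K|$ is polynomial on $W\smallsetminus W_{E_1}$. On this annulus use the coordinates $(s,E)\mapsto\phi^{s\tau(E)}(\zeta(E))$, where $\zeta$ is an integral curve of $Y_0$ and $s\in\R/\Z$. By \eqref{flow} and Lemma~\ref{calc}(i), these coordinates, their inverse and $\tau$ have polynomial $C^{2r_0}$ norms.

By the mean value theorem, $|\tau'|\ge\de^b/2$ somewhere in $[E_1,E_*]$. So $|\tau'|\ge\de^b/4$ on an interval of inverse polynomial length. There is therefore a polynomial integer $N$ such that $r=N/\tau(E)$ is a coordinate on this interval, with polynomial bounds, and covers some $[j-1,j+2]$ with $j\in\Z$.

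In the coordinates $(s,r)$ we have $\phi^1(s,r)=(s+r/N,r)$. By Lemma~\ref{slow} and interpolation between $C^0$ and $C^{2r_0}$, the $C^{r_0}$ distance from $g$ to $\phi^1$ is at most $\de^{m/30}$ times a polynomial factor. Now write
\begin{equation}\label{tele}
g^t=\phi^t\circ e_{t-1}\circ\dots\circ e_0,\qquad e_i=\phi^{-i-1}\circ g\circ\phi^i .
\end{equation}
For $|i|\le N$, the maps $\phi^i$ are shears of bounded slope. If $m$ is large, Lemma~\ref{calc}(iii) shows that $g^N$ is $\eps_0$-close to $(s+r,r)$ in $C^{r_0}$ for $r\in[j,j+1]$. Essential circles meet their images, because $g$ preserves area and fixes $0$. Moser's theorem gives alternative~(a).

\subsection{The case $W\cap\partial D\neq\emptyset$}
Here $E_*\ge2\de^5$. Put $d=\de^{C_1+1}$ and $W^i=W_{E_*-id}$ for $0\le i\le6$. Each $W^i$ contains a neighbourhood of $W^{i+1}$ of size $\asymp d$. Call a map \emph{tame} if its derivatives of each order $1\le j\le k-1$ are bounded by $\de^{-Cj}$. We may assume that $a$ exceeds the finitely many exponents $C$ that occur, and that $k>b$.

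\medskip\noindent\textbf{1. Long iterates.}
By \eqref{flow} and Lemma~\ref{calc}(i), $\phi^t$ is tame on $W$ for $|t|\le2\tau_0$. By (iii), $\phi^{\pm\tau_0}=\Id+O(\de^b)$ on $W$. Lemma~\ref{calc}(ii),(iii) shows that, for integers $|n|\le\de^{-a}$, the map $\phi^{n\tau_0}$ is tame on $W^1$ and $O(\de^{b-a})$-close to $\Id$. Hence $\phi^t$ is tame on $W^1$ for $|t|\le8\de^{-a}$.

For $0\le i\le7\de^{-a}$, the maps $e_i$ of \eqref{tele} are then tame on $W^2$. By Lemma~\ref{slow} they are $O(\de^{m/15-C})$-close to $\Id$, hence $\de^b$-close if $m$ is large. Using Lemma~\ref{calc}(ii),(iii) again, we find that on $W^3$
\begin{equation}\label{long}
g^t\text{ is tame and }|g^t-\phi^t|\le\de^a\qquad(0\le t\le7\de^{-a}).
\end{equation}

We also recover the derivative of order $k$, so that no regularity is lost in the induction. Orbits starting in $W^4$ stay in $W^3$ during these times. The chain rule gives $D^kg^{t+1}=(Dg\circ g^t)\,D^kg^t+R_t$, where $R_t$ involves only lower derivatives of $g^t$ and is $O(\de^{-Ck})$. By variation of constants, $\|D^kg^t\|\lesssim t\,\de^{-C(k+1)}$ on $W^4$. Since $k>a$, the factor $t$ is at most $\de^{-k}$. So, with an absolute $C$, we have $\|D^jg^t\|\le\de^{-Cj}$ on $W^4$ for all $1\le j\le k$.

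\medskip\noindent\textbf{2. The new triple.}
Choose $C_0$ larger than $2C$ and than $C_1+1$, and put
\[
D'=W^5,\qquad\ell'=\de^{C_0}.
\]
Then $D'$ contains $B(0,\ell')$, and its $2\ell'$-neighbourhood lies in $W^4$. By Dirichlet's theorem there is an integer $1\le t\le7\de^{-a}$ with $\de':=\operatorname{dist}(t\de,2\pi\Z)\le\de^a$. Since $\kappa=\de+O(\de^{m+1})$, we have $t=n\tau_0+O(\de^{a-1})$ for some integer $n$. By step~1, $|g^t-\Id|\lesssim\de^{a-1}$ on $W^4$. On the $\ell'$-neighbourhood of $D'$ we therefore have
\begin{gather*}
|g^t-\Id|\le\ell'/(4m),\qquad\|D^jg^t\|\le\ell'^{\,1-j}\quad(2\le j\le k),\\
\|Dg^t-\Id\|\lesssim\de^{a-1}/\ell'+\ell'\de^{-2C}\ll1 .
\end{gather*}
Our choice of $a$ also gives $\operatorname{diam}D'\le\de^{-1/20}\le\ell'\de'^{\,-1/20}$. So $(g^t,D',\ell')$ is $\de'$-admissible.

\medskip\noindent\textbf{3. The return to $\partial D$.}
A point $z$ within $\ell'$ of $\partial D'$ lies on a curve $\gamma_E$ with $E_*-6d\le E\le E_*-4d$. Follow the gradient line inwards from a point of $W\cap\partial D$. By (ii), it meets $\gamma_E$ after a length at most $6\de$. So $\phi^s(z)$ is within $6\de$ of $\partial D$ for some $s\in[0,\tau(E)]$. By \eqref{long} and Lemma~\ref{margin}, $g^{\lfloor s\rfloor}(z)$ is within $O(\de^{9/20})$ of $\partial D$. This gives alternative~(b), and completes the proof of Proposition~\ref{dich}.\qed

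\appendix
\section{Maps close to the identity}

We record the standard estimates used in Section 6.

\begin{lemma}\label{interp}
Let $m\ge5$ and $k\ge5m$. If $h$ preserves area and $\|h-\Id\|_{C^k}\le\eps$ on the unit ball, with $\eps$ small, then $h$ is $O(\eps^m)$-close in $C^1$ to the time-one map of $K[h]$ on the ball of radius $\frac12$.
\end{lemma}

\begin{proof}
On slightly shrinking balls we construct Hamiltonians $H_r$ such that $\nabla H_r=O(\eps)$ and $h=\phi^1_{H_r}+O(\eps^r)$ in $C^{k-3r}$. Start with $H_1=0$. Given $H_r$, the area-preserving map $e=\phi_{H_r}^{-1}\circ h$ is $O(\eps^r)$-close to $\Id$. Writing $\beta_e=-dS$, we have $X_S=e-\Id+O(\eps^{2r})$, and $H_{r+1}=H_r+S$ has the required properties.

Let $H=H_m$. In $C^2$ we have $\beta_{h^j}=\beta_{\phi_H^j}+O(\eps^m)$ for $j\le m$. The curve $t\mapsto\beta_{\phi_H^t}$ has derivative $-dH$ at $t=0$, and its derivative of order $m+1$ is $O(\eps^{m+1})$. By the definition of the $c_j$, we get $dK[h]=dH+O(\eps^m)$ in $C^2$.
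\end{proof}

\begin{lemma}\label{calc}
Fix $r\ge1$ and write $\|u\|_\lambda=\max_{0\le j\le r}\lambda^j\sup\|D^ju\|$. Constants depend on $r$.
\begin{itemize}
\item[(i)] Suppose that, on an invariant set, a vector field has $C^r$ norm $O(1)$ and its flow satisfies $\|D\phi^t\|\le\Lambda$ for $|t|\le\tau$, where $\Lambda,\tau\ge1$. Then $\|D^j\phi^t\|\lesssim\Lambda(\tau\Lambda^2)^{j-1}$ there, for $1\le j\le r$ and $|t|\le\tau$.
\item[(ii)] Let $b\le r$. If $|u|\lesssim\de^b$ and $\|D^ru\|\lesssim\lambda^{-r}$ on the $\lambda$-neighbourhood of a set, then $\|u\|_{\de\lambda}\lesssim\de^b$ on the set.
\item[(iii)] If $\|u_i\|_\lambda\le\eps$ on the $\lambda$-neighbourhood of a set for $1\le i\le N$, and $N\eps/\lambda$ is small, then the composition of the maps $\Id+u_i$ equals $\Id+u$ with $\|u\|_\lambda\lesssim N\eps$ on the set.
\end{itemize}
\end{lemma}

\begin{proof}
Assertion (i) follows by induction on $j$, from variation of constants in the $j$th variational equation. For (ii), the interpolation inequality on balls of radius $\lambda$ gives $\lambda^j\|D^ju\|\lesssim\de^{b(1-j/r)}\le\de^{b-j}$. For (iii), rescale to $\lambda=1$ and use $\|u_i\circ(\Id+v)\|_{C^r}\lesssim\|u_i\|_{C^r}$, valid for $\|v\|_{C^r}\le1$.
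\end{proof}

\end{document}
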